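# Boundary stabilization and exact controllability for the Saint-Venant and Euler equations with a physical vacuum: A strict Lyapunov function in weighted Sobolev spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the one-dimensional isentropic Euler equations with a physical vacuum front. They include the Saint-Venant equations with a moving shoreline on a beach of arbitrary shape. There is no friction, and the control acts at the end of the domain opposite to the front. We construct a strict Lyapunov function in weighted Sobolev spaces and show that a boundary feedback stabilizes the rest state exponentially if and only if its gain is positive. Small smooth data and small incoming waves then generate smooth solutions for all time. We also prove local exact controllability, including the position of the front, and show that the minimal control time is twice the travel time between the two ends.

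## 1 Introduction

Water on a beach ends at a shoreline, and a gas that is held by gravity ends at a vacuum. In both cases the density vanishes at an unknown front, where the two characteristic speeds coalesce. We study whether such a flow can be kept smooth and brought to rest by acting only at the other end of the domain.

For flows with positive density, boundary stabilization goes back to work such as that of J. Greenberg & T. Li [6]. In [4], J.-M. Coron, B. d'Andréa-Novel & G. Bastin introduced strict $H^2$-Lyapunov functions for conservation laws, see also [2]. M. Gugat, G. Leugering & K. Wang [9] treated a quasilinear wave equation for the gas velocity. For the Saint-Venant equations with arbitrary slope and friction, stabilization was proved by A. Hayat & P. Shang [12] and A. Hayat [11]. Controllability was studied in [8, 16]. These results need a density that is bounded away from zero. Degenerate wave equations were controlled by M. Gueye [7] and stabilized by F. Alabau-Boussouira, P. Cannarsa & G. Leugering [1], but there the differential equation is linear and the interval is fixed.

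The nonlinear problem with a physical vacuum is well-posed locally in time. This was shown by J. Jang & N. Masmoudi [14], D. Coutand & S. Shkoller [5] and M. Ifrim & D. Tataru [13], and for shorelines by D. Lannes & G. Métivier [15]. Global smooth solutions are known for expanding flows [10, 18, 24]. Near a rest state, T. Makino [20] obtained solutions on long finite time intervals. The closest result to ours is due to H. Zeng [25], who proved global existence and exponential decay near the rest state under uniform gravity. It uses a friction term that acts in the whole gas. For water on a plane beach, the hodograph transformation of G. Carrier & H. Greenspan [3] linearizes the equations, see also [22], but it does not apply to a general beach.

In this paper we remove both the positivity of the density and the interior damping. For every adiabatic exponent, every length and every smooth topography with a transversal front, we prove exponential stability, global existence and local exact controllability in every time above the minimal one. To our knowledge, these properties were open for smooth nonlinear flows with a physical vacuum.

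As in [9], our Lyapunov function consists of an energy and an exponentially weighted product term, repeated for the derivatives. The degenerate weights are those of [14], used in Eulerian variables as in [13]. At the front the product term alone has the wrong sign. We correct it with a lower order multiplier of Morawetz type [21], compare [1, 25]. For the controllability we exchange time and space as T. Li & B. Rao do in [16], but we start from the degenerate end.

The paper has the following structure. Section 2 contains the model and Section 3 its local well-posedness. In Section 4 we define the Lyapunov function and state its decay (Theorem 4.2 and Corollary 4.3). The proofs follow in Section 5. Global solutions are obtained in Section 6 (Theorem 6.1) and exact controllability in Section 7 (Theorem 7.1).

## 2 The Euler equations with a physical vacuum and a degenerate wave equation

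Let $\gamma>1$ and put
$$\beta=\gamma-1,\qquad \alpha=\frac1\beta,\qquad \nu=\frac1{\alpha+1}=\frac\beta\gamma .$$
Consider a gas with density $\rho$, velocity $u$ and pressure $\rho^\gamma$ in a potential $\Phi$. With the enthalpy $h=\alpha\gamma\rho^\beta$ and $H=\Phi(0)-\Phi$, the Euler equations read
$$h_t+uh_x+\beta hu_x=0,\qquad u_t+uu_x+h_x=H'(x),\qquad X(t)<x<L. \tag{2.1}$$
The characteristic speeds are $u\pm c$ with $c=\sqrt{\beta h}$. For $\gamma=2$ these are the Saint-Venant equations. Then $h$ and $H$ are the actual depth and the still-water depth, multiplied by the gravity constant.

A *state* is a triple $U=(X,h,u)$ with $X<L$, $h,u\in C^\infty([X,L])$ and
$$h(X)=0,\qquad h_x(X)>0,\qquad h>0\ \text{ on }(X,L].$$
The condition $h_x(X)>0$ is the physical vacuum condition. A *solution* is a family of states that satisfies (2.1) and is $C^\infty$ in $(t,x)$ up to the boundary. Differentiating $h(t,X(t))=0$ gives $X'=u(t,X)$.

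### 2.1 Stationary states and the feedback law

Our only assumption on the topography is
$$H\in C^\infty(\mathbb R),\qquad H(0)=0,\qquad \sigma:=H'(0)>0,\qquad H>0\ \text{ on }(0,L]. \tag{2.2}$$
Then $\bar U=(0,H,0)$ is a rest state. For small $\epsilon$ there are further rest states $\bar U_\epsilon=(X_\epsilon,H+\epsilon,0)$, where $H(X_\epsilon)=-\epsilon$.

We write $\eta=h-H$ and prescribe
$$u(t,L)=G(\eta(t,L))+d(t). \tag{2.3}$$
Here $G$ is smooth, $G(0)=0$, and $k=G'(0)$ is the gain. The smooth function $d$ is an incoming wave or an open-loop control. For example, the absorbing condition that fixes the incoming Riemann invariant $u-2\alpha c$ has the gain $k=(\beta H(L))^{-1/2}$.

### 2.2 A wave equation for the particle positions

Let $\omega(\xi)=\xi$, or $\omega(\xi)=\omega_0\xi(1-\xi)$ with $\omega_0>0$. Define $y(t,\xi)$ by
$$\int_{X(t)}^{y(t,\xi)}h^\alpha\,dx=\int_0^\xi\omega^\alpha\,d\xi'. \tag{2.4}$$
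The $\nu$-th powers of both sides are smooth functions of their upper limits, with positive derivative at the front. Hence $y$ is smooth up to $\xi=0$, and $J=y_\xi>0$. Conservation of mass gives $y_t=u$, and (2.4) gives $h=\omega J^{-\beta}$. With $q=J^{-\gamma}$, the momentum equation becomes
$$y_{tt}+\omega'q+\nu\omega q_\xi=H'(y). \tag{2.5}$$
Conversely, a smooth solution of (2.5) with $y_\xi>0$ yields a solution of (2.1) by the same formulas. We use the notation
$$J(q)=q^{-1/\gamma},\qquad A(q)=-J'(q)>0.$$

## 3 Well-posedness near the rest state

### 3.1 Weighted inequalities

From now on, an integer subscript on a function of space denotes a space derivative of that order. For smooth $f$ on $[0,\ell]$ put
$$|f|_b^2=\int_0^\ell s^bf^2\,ds,\qquad \|f\|_{n,b}^2=\sum_{j=0}^n|f_j|_{b+j}^2 .$$
The constants below are uniform for $\ell$ in compact subsets of $(0,\infty)$. For $b>-1$, Hardy's inequality gives
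$$|f-f(\ell)|_b\le C|f_1|_{b+2},\qquad |f|_b\le C\big(|f|_{b+2}+|f_1|_{b+2}\big). \tag{3.1}$$

**Lemma 3.1.** *Let $b,b'>-1$, $0\le l\le n$ and $0\le m<n'$. Put $p=b+2l-n$ and $p'=b'+2m+1-n'$.*

1. *If $e>-1$ and $e\ge p$, then $|f_l|_e\le C\|f\|_{n,b}$.*
2. *If $e\ge0$ and $e>p'$, then $\sup s^{e/2}|g_m|\le C\|g\|_{n',b'}$.*
3. *If $e\ge\max\{0,p\}$ and $e>\max\{p',p+p'\}$, then $|f_lg_m|_e\le C\|f\|_{n,b}\|g\|_{n',b'}$.*

*Proof.* For the first claim, apply (3.1) $n-l$ times and use $e+2(n-l)\ge b+n$. For the second, choose $e'$ with $\max\{0,p'+1\}\le e'<e+1$. Then
$$s^{e/2}|g_m(s)|\le C|g_m(\ell)|+\int_0^\ell \tilde s^{\,e/2}|g_{m+1}|\,d\tilde s\le C|g_m(\ell)|+C|g_{m+1}|_{e'} .$$
The Sobolev inequality on $[\ell/2,\ell]$ and the first claim bound the right-hand side. For the third claim, use the first with the exponent $\max\{0,p\}$ and the second with $e-\max\{0,p\}$. ∎

For states with $|X|\le L/2$ we take $s=x-X$ and measure the distance to $\bar U$ by
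$$\|U\|_n^2=X^2+\|\eta\|_{n,\alpha-1}^2+\|u\|_{n,\alpha}^2 .$$
We fix an integer $N>\alpha+3$. For the Saint-Venant equations one can take $N=5$. Lemma 3.1 gives
$$\|\eta\|_{C^1}+\|u\|_{C^1}+\sum_{j<N}\big(|\eta_j(L)|+|u_j(L)|\big)\le C\|U\|_N. \tag{3.2}$$

### 3.2 Local existence and uniqueness

Where $h>0$, system (2.1) is strictly hyperbolic. Suppose that
$$|u|<c\quad\text{and}\quad 1+c\,G'(\eta)\ne0\qquad\text{at }x=L. \tag{3.3}$$
Then exactly one characteristic enters at $x=L$, and (2.3) can be solved for its Riemann invariant. We call an initial state *compatible* if (2.3) and all its time derivatives, computed from (2.1), hold at $(0,L)$. In regions where $h$ is bounded away from zero, we use the following classical facts [17].

- **(C1)** Two solutions that agree on an interval at some time agree in the domain of determinacy of that interval.
- **(C2)** Under (3.3), smooth compatible data generate a unique smooth solution of the mixed problem near $(0,L)$.
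- **(C3)** Suppose that this solution is bounded in $C^1$ in a bounded domain of determinacy, and that (3.3) holds uniformly. Then all its derivatives are bounded there.

**Lemma 3.2.** *Two solutions whose states at time $t_0$ coincide near the front coincide in a neighbourhood of $(t_0,X(t_0))$.*

*Proof.* Take $\omega=\xi$ and let $w$ be the difference of the two solutions of (2.5). By the mean value formula,
$$w_{tt}-\nu\xi^{-\alpha}(\xi^{\alpha+1}\hat a\,w_\xi)_\xi=\hat b\,w$$
with smooth functions $\hat a>0$ and $\hat b$. For small $\xi_0$ and $K\ge\sup\sqrt{\nu\xi\hat a}$, the energy
$$e(t)=\int_0^{\xi_0-K(t-t_0)}\xi^\alpha\big(w^2+w_t^2+\nu\xi\hat a\,w_\xi^2\big)\,d\xi$$
satisfies $e(t_0)=0$ and $e'\le Ce$. Hence $w=0$ near the front for $t\ge t_0$. Time reversal gives the case $t\le t_0$. ∎

**Lemma 3.3.** *For every compatible state that satisfies (3.3), problem (2.1), (2.3) has a solution on some interval $[0,t_1]$. It is unique as long as (3.3) holds.*

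*Proof.* Uniqueness follows from Lemma 3.2, (C1) and (C2). We prove existence in three steps.

*Step 1: Reduction.* Extend the data smoothly beyond $L$ to an interval at whose right end $h$ has a second simple zero. Take $\omega=\omega_0\xi(1-\xi)$, with $\omega_0$ chosen to match the total mass. Then (2.4) defines smooth initial values for $y$ and $v=y_t$ on $[0,1]$. It suffices to solve (2.5) with these values. Indeed, by (C1) the resulting flow agrees for a short time with the solution from (C2) near a point slightly to the left of $L$, so the two can be glued.

*Step 2: Approximation.* In this proof the norms are taken with $\omega$ in place of $s$. Lemma 3.1 applies on each half of $[0,1]$. Let $\Pi_M$ be the orthogonal projection in $L^2(\omega^\alpha d\xi)$ onto the polynomials of degree at most $M$. If $\pi$ is such a polynomial, then $\partial^j(\omega^{\alpha+j}\pi_j)$ is $\omega^\alpha$ times another one. Thus $j$ integrations by parts give, for smooth $f$,
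$$\int_0^1\omega^{\alpha+j}\,\partial^j(f-\Pi_Mf)\,\pi_j\,d\xi=0. \tag{3.4}$$
So $\Pi_M$ is an orthogonal projection for every norm $\|\cdot\|_{n,\alpha}$, and $\Pi_Mf\to f$ in $C^\infty$. For large $M$ we solve the ordinary differential equation
$$y_{tt}=\Pi_M\big[H'(y)-\omega'q-\nu\omega q_\xi\big],\qquad q=y_\xi^{-\gamma},$$
in the space of these polynomials, with the projected initial values.

*Step 3: Uniform bounds.* Put $Z_n=\|y\|_{n,\alpha}+\|v\|_{n,\alpha}+\|q\|_{n,\alpha+1}$ and
$$F_n=\sum_{j\le n}\int_0^1\omega^{\alpha+j}\big(y_j^2+v_j^2+\nu\omega A(q)q_j^2\big)\,d\xi .$$
While $q$ stays in a fixed compact subset of $(0,\infty)$, $F_n$ is comparable to $Z_n^2$. We have $q_t=-v_\xi/A$ and
$$\partial^j(\omega'q+\nu\omega q_\xi)=\nu\omega^{-\alpha-j}(\omega^{\alpha+j+1}q_j)_\xi+C_jq_{j-1}$$
with constants $C_j$, where $C_0=0$. When we test with $v_j$, the projection disappears by (3.4). After an integration by parts the terms with $v_{j+1}$ cancel, and we obtain
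$$\begin{aligned}\tfrac12F_n'=\sum_{j\le n}\int_0^1\Big\{&\omega^{\alpha+j}v_j\big(y_j+\partial^jH'(y)-C_jq_{j-1}\big)\\&+\nu\omega^{\alpha+j+1}\big(\tfrac12A_tq_j^2-Aq_j[\partial^j,A^{-1}]v_\xi\big)\Big\}\,d\xi .\end{aligned}$$

Let $n>2\alpha+9$. For $f\in\{y,v,q\}$ and $1\le m\le(n+1)/2$, Lemma 3.1 gives
$$\sup|f|+\sup\omega^{(m-1)/2}|f_m|\le CZ_{n-1}. \tag{3.5}$$
By the chain rule, $\partial^jH'(y)$ consists of products of derivatives of $y$ of total order $j$. The commutator consists of products of derivatives of $q$ and one derivative of $v$, of total order $j+1$, with each order between $1$ and $j$. In each product, estimate a factor of highest order by $Z_n$ and the other factors by (3.5). The available power of $\omega$ is sufficient in each case. This yields
$$F_n'\le C(Z_{n-1})(1+F_n)$$
with a nondecreasing function $C(\cdot)$ that is independent of $M$.

For one fixed such $n$, this inequality and $\sup|q_t|\le CZ_n$ give a common existence interval $[0,t_1]$ with uniform bounds. By induction and Gronwall's lemma, all $Z_n$ are bounded on the same interval. The equation then bounds $y_{tt}$ in every norm. By the Arzelà–Ascoli theorem, a subsequence converges in $C^1([0,t_1];C^\infty)$ to a solution of (2.5). The equation shows that it is smooth in $t$. ∎

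## 4 Exponential stability

For $j\ge0$ we write $a=\alpha+j$ and define
$$E_j=\frac12\int_X^Lh^{a-1}\big(\eta_j^2+\beta hu_j^2\big)\,dx .$$
The energy $E_j$ is dissipated only at $x=L$. To obtain dissipation in the interior, we use
$$P_j=\int_X^L\Lambda\,h^a\eta_ju_j\,dx,\qquad \Lambda(x)=\exp\big(\lambda\max\{x-x_0,0\}\big).$$
A large $\lambda$ takes care of the topography in $x>x_0$. At the front, however, the derivative of $P_j$ contains the two parts of the energy with the factors $(1-a)\sigma$ and $a\sigma$. For $a>1$ these have opposite signs. We therefore add a term that moves dissipation from one part to the other:
$$Q_j=\int_X^Lh^{a-1}\eta_j\varphi_j\,dx,\qquad \varphi_j(x)=-\int_x^Lu_j\,dx'.$$
With small constants $\varepsilon,\kappa>0$, the Lyapunov function is
$$V=\sum_{j=0}^N\kappa^j\big(E_j-\varepsilon W_j\big),\qquad W_j=P_j+\theta_jQ_j,\qquad \theta_j=\frac{\sigma}{2}\Big(a-\frac12\Big). \tag{4.1}$$

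### 4.1 Equivalence of $\sqrt V$ and the weighted norm

Define
$$\Gamma_j^u=\Lambda'h+(1-a)\Lambda h_x+2\theta_j,\qquad \Gamma_j^\eta=\Lambda'h+a\Lambda h_x-2\theta_j .$$

**Lemma 4.1.** *There are $x_0\in(0,L)$, $\lambda>0$ and $\delta_0\in(0,1]$ such that every state with $\|U\|_N\le\delta_0$ has the following properties.*

1. *$C^{-1}s\le h\le Cs$ on $[X,L]$, and $h_x(X)\ge\sigma/2$.*
2. *$\Gamma_j^u\ge\sigma/4$ and $\Gamma_j^\eta\ge\sigma/4$ almost everywhere, for $j\le N$.*
3. *For each $n\ge N$, the sum $\sum_{j\le n}E_j$ is comparable to $\|U\|_n^2$. Moreover $|W_j|\le CE_j$ for $j\le N$.*

*In particular, $V$ is comparable to $\|U\|_N^2$ if $\varepsilon$ is small.*

*Proof.* Choose $x_0$ such that $|H'-\sigma|\le\sigma/(8(\alpha+N))$ on $[-x_0,x_0]$. By (3.2), for small $\delta_0$ we have $|X|\le x_0/2$ and
$$|h_x-\sigma|\le\frac{\sigma}{4(\alpha+N)}\ \text{ on }[X,x_0],\qquad h\ge\frac12\min_{[x_0,L]}H\ \text{ on }[x_0,L].$$
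This gives the first claim.

On $[X,x_0)$ we have $\Lambda=1$, so
$$\Gamma_j^u=\frac\sigma2+(1-a)(h_x-\sigma),\qquad \Gamma_j^\eta=\frac\sigma2+a(h_x-\sigma).$$
Both are at least $\sigma/4$. On $(x_0,L]$ both are at least $\Lambda\big(\lambda h-(\alpha+N)(|h_x|+\sigma)\big)$, which exceeds $\sigma/4$ for large $\lambda$.

Since $H(X)=-\eta(X)$, we have $|X|\le C\|\eta\|_{N,\alpha-1}$. With the first claim this proves the comparability. Finally, (3.1) gives
$$|\varphi_j|_{a-1}\le C|u_j|_{a+1}\le CE_j^{1/2}, \tag{4.2}$$
and $|W_j|\le CE_j$ follows from the Cauchy–Schwarz inequality. ∎

### 4.2 Exponential decay of the Lyapunov function

We write $|d(t)|_N^2=\sum_{j\le N}|d^{(j)}(t)|^2$.

**Theorem 4.2 (Strict Lyapunov function).** *Assume (2.2), $N>\alpha+3$ and $k>0$. There are constants $\varepsilon,\kappa,\delta_1,\mu,C>0$ such that $V$ is comparable to $\|U\|_N^2$ for $\|U\|_N\le\delta_1$, and every solution of (2.1), (2.3) satisfies*
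$$\frac{d}{dt}V\le-2\mu V+C|d(t)|_N^2 \tag{4.3}$$
*at all times at which $\|U(t)\|_N\le\delta_1$.*

**Corollary 4.3 (Decay of the norm and necessity of $k>0$).**

1. *Let $k>0$. If $\|U\|_N\le\delta_1$ on $[0,t]$, then*
$$\|U(t)\|_N^2\le Ce^{-2\mu t}\|U(0)\|_N^2+C\int_0^te^{-2\mu(t-t')}|d(t')|_N^2\,dt'. \tag{4.4}$$
2. *Let $k\le0$ and $d=0$. Then there are no constants $\delta,\mu,C>0$ such that every compatible state with $\|U(0)\|_N\le\delta$ generates a global solution with $\|U(t)\|_N\le Ce^{-\mu t}\|U(0)\|_N$.*

## 5 Proofs of Theorem 4.2 and Corollary 4.3

Throughout this section we consider a solution with $\|U\|_N\le\delta_0$. We write $D=\partial_t+u\partial_x$ and $B_j=\eta_j(L)^2+u_j(L)^2$.

### 5.1 Time derivative of the Lyapunov function

**Lemma 5.1.** *For every $j\ge0$ we have*
$$D\eta_j+\beta h^{1-a}(h^au_j)_x=f^j,\qquad Du_j+(\eta_j)_x=g^j. \tag{5.1}$$
*If $n\ge\max\{j,N\}$ and $n'=\max\{N,n-1\}$, the right-hand sides satisfy*
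$$|f^j|_{a-1}+|g^j|_a\le C\Big(\sum_{i<j}E_i\Big)^{1/2}+C\|U\|_{n'}\|U\|_n. \tag{5.2}$$

*Proof.* System (2.1) reads $\eta_t+uh_x+\beta hu_x=0$, $Du+\eta_x=0$. Differentiate $j$ times and note that $\beta a=1+\beta j$. This gives (5.1) with $f^0=u\eta_x$ and $g^0=0$, for which (5.2) follows from (3.2). For $j\ge1$ we obtain
$$f^j=-H^{(j+1)}u-\sum_{l=2}^j\Big[\binom j{l-1}+\beta\binom jl\Big]\big(H^{(l)}+\eta_l\big)u_{j+1-l},\qquad g^j=-\sum_{l=1}^j\binom jl u_lu_{j+1-l}.$$
The linear terms contain only $u_i$ with $i<j$, and $|u_i|_{a-1}\le CE_i^{1/2}$.

Each quadratic term is a product of derivatives of orders $l$ and $m$ with $1\le m\le l\le j$ and $l+m=j+1$. In particular $m<n'$. We apply the third part of Lemma 3.1, with the exponent $\alpha-1$ for a factor $\eta$ and $\alpha$ for a factor $u$. For both $f^j$ and $g^j$ the target exponent is $e=b+b'-\alpha+j\ge0$. We have
$$e-p-p'=n+n'-\alpha-j-3>0,\qquad e-p'=b-\alpha+j-2m-1+n'\ge n'-3>0,$$
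and $e-p=b'-\alpha+j+n-2l$. The last number is nonnegative if $b'=\alpha$. If $b'=\alpha-1$, the factor of order $l$ is the factor $u$ in $f^j$. Then $l\le j-1$, and again $e\ge p$. ∎

Put $R_j=E_j^{1/2}\big(|f^j|_{a-1}+|g^j|_a\big)+\|U\|_N(E_j+B_j)$.

**Lemma 5.2.** *We have*
$$E_j'=-\beta(h^a\eta_ju_j)(L)+O(R_j)\qquad(j\ge0), \tag{5.3}$$
$$W_j'\ge\frac\sigma8E_j-CB_j-CR_j\qquad(0\le j\le N). \tag{5.4}$$

*Proof.* Since $Dh=-\beta hu_x$, for $b>-1$ and Lipschitz $\psi$ we have
$$\frac d{dt}\int_X^Lh^b\psi\,dx=\int_X^Lh^b\big(D\psi+(1-\beta b)u_x\psi\big)\,dx-(uh^b\psi)(L).$$
To see this, integrate from a particle path and let that path tend to the front. We apply this formula to $E_j$, $P_j$ and $Q_j$. By (3.2) and (4.2), its terms with $u_x\psi$ and $u(L)$, the term with $D\Lambda=u\Lambda'$, and all terms with $f^j$ or $g^j$ are $O(R_j)$. No integration by parts below produces a contribution at $x=X$, because $h^a$ vanishes there.

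For the energy, (5.1) gives
$$E_j'=-\beta\int_X^L\big[\eta_j(h^au_j)_x+h^au_j(\eta_j)_x\big]\,dx+O(R_j),$$
which is (5.3). For the product term we obtain
$$\begin{aligned}P_j'&=-\frac12\int_X^L\Big[\beta\Lambda h^{1-a}\big((h^au_j)^2\big)_x+\Lambda h^a(\eta_j^2)_x\Big]dx+O(R_j)\\
&=\frac12\int_X^L\Big[\big(\Lambda'h+(1-a)\Lambda h_x\big)\beta h^au_j^2+\big(\Lambda'h+a\Lambda h_x\big)h^{a-1}\eta_j^2\Big]dx+O(B_j+R_j).\end{aligned}$$

Integrating the second equation of (5.1) from $x$ to $L$ yields
$$D\varphi_j=-\eta_j+\eta_j(L)+(uu_j)(L)-\int_x^L(u_xu_j+g^j)\,dx'.$$
By (3.1), the last integral is bounded in $|\cdot|_{a-1}$ by $C\|U\|_N|u_j|_a+C|g^j|_a$. Since $(\varphi_j)_x=u_j$, $\varphi_j(L)=0$ and $h^{a-1}$ is integrable, we get
$$Q_j'=\int_X^L\big[\beta h^au_j^2-h^{a-1}\eta_j^2\big]\,dx+O\big(E_j^{1/2}B_j^{1/2}+R_j\big).$$
Hence
$$W_j'=\frac12\int_X^L\big[\Gamma_j^u\,\beta h^au_j^2+\Gamma_j^\eta\,h^{a-1}\eta_j^2\big]\,dx+O\big(B_j+E_j^{1/2}B_j^{1/2}+R_j\big).$$
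Lemma 4.1 and Young's inequality give (5.4). ∎

Next we consider the boundary term in (5.3). Put $S=\sum_{i\le N}(E_i+B_i)$.

**Lemma 5.3.** *Let (2.3) hold with $k>0$. There is $c_0>0$ such that for $j\le N$*
$$\beta(h^a\eta_ju_j)(L)\ge c_0B_j-C\sum_{i<j}B_i-C|d|_N^2-C\|U\|_NS. \tag{5.5}$$

*Proof.* Let $z=(\eta,u)^\top$, $\bar c^2=\beta H(L)$ and $\mathsf A=\begin{pmatrix}0&\bar c^2\\1&0\end{pmatrix}$. By induction, (2.1) shows that at $x=L$ the derivative $\partial_t^jz$ is a sum of

- the term $(-\mathsf A)^jz_j$,
- linear terms in $z_0,\dots,z_{j-1}$,
- monomials of degree at least two and total order at most $j$.

Each monomial has at most one factor of order $N$, so it is $O(\|U\|_NS^{1/2})$ by (3.2). In the same way, $\partial_t^jG(\eta)=k\,\partial_t^j\eta+O(\|U\|_NS^{1/2})$.

Now differentiate (2.3) $j$ times and use $\mathsf A^2=\bar c^2I$. At $x=L$ we obtain
$$u_j=k\eta_j+\mathcal E\quad(j\text{ even}),\qquad \eta_j=k\bar c^2u_j+\mathcal E\quad(j\text{ odd}),$$
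where $\mathcal E^2\le C\sum_{i<j}B_i+C|d|_N^2+C\|U\|_N^2S$. In both cases the factor of proportionality is positive. Young's inequality gives (5.5). ∎

### 5.2 Proof of Theorem 4.2

For $j\le N$, estimate (5.2) with $n=N$ gives
$$R_j\le CE_j^{1/2}\Big(\sum_{i<j}E_i\Big)^{1/2}+C\|U\|_NS .$$
Fix $\varepsilon$ so small that $\varepsilon|W_j|\le E_j/2$ and that $\varepsilon$ times the term $CB_j$ in (5.4) is at most $c_0B_j/2$. Then (5.3)–(5.5) and Young's inequality yield constants $c_1,C_1>0$ with
$$(E_j-\varepsilon W_j)'\le-c_1(E_j+B_j)+C_1\sum_{i<j}(E_i+B_i)+C_1|d|_N^2+C_1\|U\|_NS .$$
Multiply by $\kappa^j$, where $\kappa=\min\{1/2,\,c_1/(4C_1)\}$, and sum over $j$. Apart from the term with $\|U\|_NS$, the coefficient of $E_i+B_i$ is at most $-c_1\kappa^i+2C_1\kappa^{i+1}\le-c_1\kappa^i/2$. Therefore
$$V'\le-\Big(\frac{c_1\kappa^N}2-2C_1\|U\|_N\Big)S+2C_1|d|_N^2 .$$
Choose $\delta_1\le\min\{\delta_0,\,c_1\kappa^N/(8C_1)\}$. Since $V\le\frac32S$, inequality (4.3) follows. ∎

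### 5.3 Proof of Corollary 4.3

The first part follows by integrating (4.3).

For the second part, suppose that such constants exist. Start from the state $(0,H,\epsilon u_*)$ with $0\ne u_*\in C_c^\infty(0,L)$ and small $\epsilon>0$. This state is compatible. Since $k\le0$, we have $(\eta u)(L)\le C\|U\|_N^3$. Also $R_0\le C\|U\|_N^3$, so (5.3) gives $E_0'\ge-C\|U\|_N^3$. Integration over $(0,\infty)$ yields $E_0(0)\le C\epsilon^3$. But $E_0(0)$ is a positive multiple of $\epsilon^2$, which is a contradiction for small $\epsilon$. ∎

## 6 Global solutions

We now show that the decay of $V$ prevents any loss of smoothness, both in the interior and at the front. Only the norm of order $N$ has to be small.

**Theorem 6.1 (Global existence and exponential stability).** *Assume (2.2), $N>\alpha+3$ and $k>0$. There is $\delta>0$ with the following property. If the initial state is compatible and*
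$$\|U(0)\|_N+\sup_{t\ge0}|d(t)|_N\le\delta,$$
*then (2.1), (2.3) has a unique solution on $[0,\infty)$, and (4.4) holds for all $t\ge0$. In particular, for $d=0$,*
$$|X(t)|+\|h(t)-H\|_{C^1}+\|u(t)\|_{C^1}\le Ce^{-\mu t}\|U(0)\|_N .$$

*Proof.* Decrease $\delta_1$ so that (3.3) holds uniformly for $\|U\|_N\le\delta_1$. Choose $\delta\le\delta_1/2$ so small that the right-hand side of (4.4) is at most $\delta_1^2/4$. Let $[0,T_m)$ be the maximal existence interval of the solution from Lemma 3.3. By continuity, $\|U\|_N\le\delta_1/2$ on $[0,T_m)$, and (4.4) holds there.

Suppose that $T_m<\infty$. By (3.2), the solution is bounded in $C^1$. We apply (C3) to the interval $[L/2,L]$, starting at a time close to $T_m$. It follows that every $B_j$ is bounded on $[0,T_m)$. For $n>N$, estimates (5.2) and (5.3) then give
$$\frac d{dt}\sum_{j\le n}E_j\le C_n+C_n\big(1+\|U\|_{n-1}\big)\sum_{j\le n}E_j .$$
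By induction, all norms $\|U\|_n$ are bounded on $[0,T_m)$. Lemma 3.1 bounds all space derivatives, and (2.1) bounds all time derivatives.

Thus the solution extends smoothly to $t=T_m$. By Lemma 4.1 its value there is a state, and this state is compatible. Lemma 3.3 continues the solution beyond $T_m$. The continuation is smooth across $t=T_m$, because the state determines all time derivatives. This contradicts the choice of $T_m$. ∎

## 7 Exact boundary controllability

The travel time of sound between the front and the point $x$ in the rest state is
$$\tau(x)=\int_0^x\frac{dx'}{\sqrt{\beta H(x')}}<\infty .$$

**Theorem 7.1 (Exact controllability and minimal time).** *Assume (2.2) and $N>\alpha+7$.*

1. *For every $T>2\tau(L)$ there is $\delta>0$ such that any two states with $\|U^0\|_N,\|U^1\|_N\le\delta$ are joined by a solution of (2.1) on $[0,T]$ with $U(0)=U^0$ and $U(T)=U^1$.*
2. *If $T<2\tau(L)$ and $\epsilon\neq0$ is small, no solution on $[0,T]$ joins $\bar U$ to the rest state $\bar U_\epsilon$.*

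In the first part, the solution that we construct satisfies (3.3) for any given $G$ with $k\ge0$, provided $\delta$ is small. So it is the unique solution of (2.1), (2.3) for the control $d=u(\cdot,L)-G(\eta(\cdot,L))$.

### 7.1 Solutions with a prescribed front

Take $L_1>L$ with $H>0$ on $(0,L_1]$, and take $\omega=\xi$. Let $\bar y:[0,\xi_1]\to[0,L_1]$ and $\bar q$ describe the rest state. As in [3, 20], we use the square root of the space variable and put $\xi=\nu r^2/4$ for $0\le r\le r_1$. Differentiating (2.5) in $\xi$ gives
$$q_{rr}+\frac{2\alpha+3}{r}q_r=(A(q)q_t)_t+H''(y)J(q),\qquad y_r=\frac{\nu r}2J(q). \tag{7.1}$$
If $Y(t)$ is the position of the front, then (2.5) at $\xi=0$ gives
$$y=Y,\qquad q=H'(Y)-Y'',\qquad q_r=0\qquad\text{at }r=0. \tag{7.2}$$
Conversely, a solution of (7.1), (7.2) that is smooth in $(t,\xi)$ solves (2.5). Indeed, the difference of the two sides of (2.5) is then independent of $\xi$ and vanishes at $\xi=0$.

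We treat $r$ as the evolution variable. The singular term in (7.1) then acts as a damping.

**Lemma 7.2.** *Let $\Theta>0$. If $Y$ is smooth and $\Theta$-periodic and $\|Y\|_{C^4}$ is small, then (2.5) has a smooth $\Theta$-periodic solution on $\mathbb R\times[0,\xi_1]$ with $y(t,0)=Y(t)$ and*
$$|y-\bar y|+|y_t|+|q-\bar q|\le C\|Y\|_{C^4}.$$

*Proof.* Put $w=y-\bar y$ and $p=q-\bar q$. For $\epsilon>0$ consider, on $\mathbb R/\Theta\mathbb Z$,
$$p_{rr}+\frac{2\alpha+3}{r+\epsilon}p_r=(A(q)p_t)_t+H''(y)J(q)-H''(\bar y)J(\bar q),\qquad w_r=\frac{\nu r}2\big(J(q)-J(\bar q)\big),$$
with the initial values given by (7.2). This is a regular symmetrizable hyperbolic system for $(w,p,p_t,p_r)$. It has a smooth solution, which can be continued as long as its Sobolev norms stay bounded and $q$ stays away from zero [19, Chapter 2]. Define
$$\mathcal F_n(r)=\sum_{j\le n}\int_0^\Theta\Big[(\partial_t^jw)^2+(\partial_t^jp)^2+(\partial_t^jp_r)^2+A(q)(\partial_t^{j+1}p)^2\Big]dt .$$

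Suppose that $|w|+|p|+|p_t|+|p_r|\le\frac12\min\bar q$. Differentiate the first equation $j$ times in $t$ and test with $\partial_t^jp_r$. The term with $(r+\epsilon)^{-1}$ has a favourable sign, and $A(q)_r$ is bounded. The Moser inequalities [19] give
$$\big\|\partial_t[\partial_t^j,A]p_t\big\|_{L^2}\le C\big(\|A_t\|_{L^\infty}\|p_t\|_{H^j}+\|p_t\|_{L^\infty}\|A_t\|_{H^j}\big)\le C\|p\|_{H^{j+1}}.$$
They also bound the terms without derivatives in $H^j$ by $C(\|w\|_{H^j}+\|p\|_{H^j})$. Hence $\mathcal F_n'\le C_n\mathcal F_n$ with $C_n$ independent of $\epsilon$.

Now $\mathcal F_1(0)\le C\|Y\|_{C^4}^2$ and $|w|+|p|+|p_t|+|p_r|\le C\mathcal F_1^{1/2}$. So for small $Y$ the supposed bound persists on $[0,r_1]$, and every $\mathcal F_n$ is bounded there uniformly in $\epsilon$. As $\epsilon\to0$, a subsequence of $(w,p)$ converges in $C([0,r_1];C^\infty)$.

Multiply the equation for $p$ by $(r+\epsilon)^{2\alpha+3}$, integrate from $0$ to $r$ and pass to the limit. Adding the corresponding identity for $\bar q$ and returning to $\xi$, we find
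$$q_\xi(t,\xi)=\frac1\nu\int_0^1\vartheta^{\alpha+1}\big[H''(y)J(q)-J(q)_{tt}\big](t,\vartheta\xi)\,d\vartheta,\qquad y_\xi=J(q).$$
By induction, these identities show that $y$ and $q$ are smooth up to $\xi=0$. They imply (7.1), and hence (2.5). The stated estimate follows from the bound for $\mathcal F_1$ and from $y_{t\xi}=-A(q)p_t$. ∎

In particular, every beach that satisfies (2.2) carries time-periodic waves that do not break, with any small periodic motion of the shoreline.

**Lemma 7.3.** *Let $t_1>\tau(L_1)$. Consider two smooth solutions of (2.5) on $[t_0-t_1,t_0+t_1]\times[0,\xi_1]$ that agree at $\xi=0$. If both functions $q$ are sufficiently close to $\bar q$ in the supremum norm, then the solutions agree on $[0,\xi_1]$ for all $t$ near $t_0$.*

*Proof.* In the rest state, $d\bar y/\sqrt{\beta H(\bar y)}=\sqrt{A(\bar q)}\,dr$. Hence $\int_0^{r_1}\sqrt{A(\bar q)}\,dr=\tau(L_1)$. Choose $K>1$ with $K\tau(L_1)<t_1$ and put $\zeta(r)=t_1-K\int_0^r\sqrt{A(\bar q)}\,dr'$, so that $\zeta(r_1)>0$.

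By (7.1), the differences $w$ of the functions $y$ and $p$ of the functions $q$ satisfy
$$p_{rr}+\frac{2\alpha+3}rp_r=(\hat Ap)_{tt}+O(|w|+|p|),\qquad w_r=O(|p|).$$
Here $\hat A>0$ is a smooth mean value of $A$, and $\hat A\le K^2A(\bar q)$ by the closeness assumption. Put
$$e(r)=\int_{|t-t_0|\le\zeta(r)}\big(w^2+p^2+p_r^2+\hat Ap_t^2\big)\,dt .$$
Since $\zeta'\le-\sqrt{\hat A}$, the boundary terms in $e'$ are nonpositive. So is the singular term. Thus $e'\le Ce$. By (7.2) we have $e(0)=0$, and therefore $e=0$. ∎

### 7.2 Proof of Theorem 7.1

*First part.* Choose $L<L_1<L_2$ with $H>0$ on $(0,L_2]$, and $t_1$ with $\tau(L_1)<t_1<T/2$. Use Seeley's extension operator [23] and a cut-off to extend the components $\eta,u$ of $U^0$ up to $L_2$. We obtain a state that equals the rest state near $L_2$ and has norm at most $C\delta$.

Apply Theorem 6.1 with $L_2$ in place of $L$, with $G(\eta)=\eta$ and $d=0$. Apply it again after the time reversal $(t,u)\mapsto(-t,-u)$. Together this gives a solution of (2.1) for all $t\in\mathbb R$, of norm at most $C\delta$, that passes through the extended state at $t=0$. In the same way we obtain a solution that passes through an extension of $U^1$ at $t=T$. Denote their fronts by $X^0$ and $X^1$.

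Since $N>\alpha+7$, Lemma 3.1 shows that $\eta$ and $u$ are $O(\delta)$ in $C^3$ for both solutions. By (2.1), the derivatives of a front up to order four are polynomials without constant term in the derivatives of $\eta,u$ up to order three. Hence $\|X^i\|_{C^4}\le C\delta$. Moreover, $h(t,X+s)/s$ is uniformly close to $H(s)/s$. So by (2.4) both solutions are defined for $0\le\xi\le\xi_1$, with $q$ uniformly close to $\bar q$.

With cut-off functions we build a smooth $3T$-periodic function $Y$ with $\|Y\|_{C^4}\le C\delta$ and
$$Y=X^0\ \text{ on }[-t_1,t_1],\qquad Y=X^1\ \text{ on }[T-t_1,T+t_1].$$
Let $y$ be the solution from Lemma 7.2. By Lemma 7.3, it agrees with the first solution near $t=0$ and with the second near $t=T$. For small $\delta$ we have $y(t,\xi_1)>L$ for all $t$. The restriction of the corresponding flow to $x\le L$ and $0\le t\le T$ joins $U^0$ to $U^1$. The estimate in Lemma 7.2 shows that $\eta$ and $u$ are small at $x=L$, which gives (3.3).

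*Second part.* Consider any solution with $U(0)=\bar U$. For $0\le t<\tau(L)$ define $z(t)>0$ by $\tau(z(t))=\tau(L)-t$. This is the characteristic of the rest state that starts at $(0,L)$. We claim that $X(t)=0$ and $(h,u)=(H,0)$ on $[0,z(t)]$ for all such $t\le T$.

The set of times up to which the claim holds is relatively closed. If the claim holds up to $t_0$, it extends to slightly later times, by Lemma 3.2 near the front and by (C1) on $[z(t_0)/2^m,z(t_0)]$ for a large integer $m$. This proves the claim. Since $T/2<\tau(L)$, we get $X(T/2)=0$.

Now suppose that $U(T)=\bar U_\epsilon$. The travel time of $\bar U_\epsilon$ tends to $\tau(L)$ as $\epsilon\to0$, so it exceeds $T/2$ for small $\epsilon$. The same argument backward in time gives $X(T/2)=X_\epsilon\ne0$, a contradiction. ∎

## 8 Summary and outlook

We have studied the Euler and Saint-Venant equations with a physical vacuum front and a control at the opposite end. The strict Lyapunov function (4.1) shows that every positive gain stabilizes the rest state, without friction and without a restriction on the length or on the size of the topography. Small smooth flows exist for all time, also under small persistent incoming waves. The flow and its front are locally exactly controllable for $T>2\tau(L)$, and they are not for $T<2\tau(L)$.

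Our results concern smooth data near the rest state, and we have not decided the case $T=2\tau(L)$. It would be of interest to include friction laws that become singular at the shoreline, and networks of channels with dry ends. In two space dimensions, waves can be trapped along the shore, so that new ideas are likely to be needed.
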